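# Simple U(𝔥)-finite and U(𝔥)-free modules of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex simple Lie algebra of rank $n$ with Cartan subalgebra $\mathfrak h$. We classify, in all ranks, the simple $\mathfrak g$-modules that are finitely generated over $U(\mathfrak h)$, and we determine which of them are free. The infinite-dimensional ones correspond to pairs consisting of a primitive ideal from Mathieu's list and an irreducible system of rational difference equations that satisfies an explicit local condition. We also show that an infinite-dimensional simple module is finitely generated over some Cartan subalgebra if and only if it has Gelfand–Kirillov dimension $n$. As applications, we find all possible ranks and prove a conjecture of Mendonça.

## 1. Introduction

Put $U=U(\mathfrak g)$, $R=U(\mathfrak h)=\mathbb C[\mathfrak h^*]$ and $K=\operatorname{Frac}R$. Let $Q$ be the root lattice and $U_0$ the centralizer of $\mathfrak h$ in $U$. The *rank* of a $\mathfrak g$-module $M$ is $\dim_K K\otimes_RM$. We call $M$ *$R$-finite* if it is finitely generated over $R$.

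### 1.1. Previous results

Nilsson [N1, N2] classified the $R$-free modules of rank one. He also showed that $R$-free modules of finite rank exist only in types $A$ and $C$. Grantcharov and Nguyen [GN] constructed the exponential tensor modules, which give examples of higher rank.

The strongest general results are due to Mendonça [Me]. He proved that infinite-dimensional simple $R$-finite modules are torsion free, and that they are free when the central character is not regular integral. He then studied the subcategory $\mathfrak A^{\rm irr}$ of modules whose associated almost-coherent family is irreducible. He classified its simple objects in type $C$, for $\mathfrak{sl}_3$, and partly for $\mathfrak{sl}_{n+1}$, and he conjectured the answer in the remaining cases.

For $\mathfrak{sl}_2$, Block [Bl] described all simple modules in terms of irreducible difference operators. Simple free $\mathfrak{sl}_2$-modules of every rank are constructed in [MP, LN]. Matrix forms and a family of rank two are studied in [GNZ1, GNZ2]. The simple torsion-free modules of rank one are listed in [GKM], together with a criterion for finite generation.

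To my knowledge, no classification beyond $\mathfrak A^{\rm irr}$ was known for any $\mathfrak g\neq\mathfrak{sl}_2$.

### 1.2. The parameters

**Ideals.** A weight module is *bounded* if its weight multiplicities are bounded. Its *degree* is the largest multiplicity. Let $\mathcal J$ be the set of annihilators of infinite-dimensional simple bounded modules. By Mathieu's classification (see §2), $\mathcal J$ is empty outside types $A$ and $C$. In these types it consists of the ideals $\operatorname{Ann}L(\lambda)$ for the following highest weights.

* **(A)** $\mathfrak g=\mathfrak{sl}_{n+1}$ and $\mathfrak h^*=\{(s_0,\dots,s_n):\sum s_i=0\}$. We require $\lambda_0-\lambda_1\notin\mathbb Z_{\ge0}$, and $\lambda_i-\lambda_{i+1}\in\mathbb Z_{\ge0}$ for $1\le i<n$.
* **(C)** $\mathfrak g=\mathfrak{sp}_{2n}$ with $n\ge2$, and $\mathfrak h^*=\{(s_1,\dots,s_n)\}$. We require $\lambda_i\in\frac12+\mathbb Z$, $\lambda_1\ge\dots\ge\lambda_n$ and $\lambda_{n-1}+\lambda_n\ge-2$.

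For $J\in\mathcal J$, fix such a $\lambda$ and let $d(J)$ be the degree of $L(\lambda)$. Formulas for this degree are given in [Ma].

**Difference systems.** For $\beta\in Q$ and $r\in K$ put $(\sigma_\beta r)(s)=r(s-\beta)$. Define
$$D=\bigoplus_{\beta\in Q}R\,t^\beta\ \subset\ B=\bigoplus_{\beta\in Q}K\,t^\beta,\qquad t^\beta t^\gamma=t^{\beta+\gamma},\qquad t^\beta r=\sigma_\beta(r)t^\beta .$$
A *difference system* is a $B$-module $V$ of finite dimension over $K$. In a basis, $t^\beta v=A_\beta\,\sigma_\beta(v)$, where $A_\beta\in GL_m(K)$ and $A_{\beta+\gamma}=A_\beta\,\sigma_\beta(A_\gamma)$.

The algebra $D$ is the ring of differential operators on the torus $T=\operatorname{Hom}(Q,\mathbb C^*)$. By the work of Loeser and Sabbah [LS1, LS2], irreducible difference systems correspond to simple holonomic $D$-modules on $T$ with nonzero Euler characteristic.

**Exponents.** A *rational hyperplane* is a hyperplane $H=\{\ell=\text{const}\}\subset\mathfrak h^*$, where $\ell$ is linear and $\ell(Q)=\mathbb Z$. The choice of $\ell$ rather than $-\ell$ is an *orientation*. Let $R_H$ be the local ring of $H$, with uniformizer $\pi_H$.

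Take $\gamma\in Q$ with $\ell(\gamma)\gg0$, and write the Smith normal form of $A_\gamma^{-1}A_{-\gamma}$ over $R_H$ as $\operatorname{diag}(\pi_H^{e_1},\dots,\pi_H^{e_m})$. The integers $e_j$ are the *exponents* of $V$ along $H$. By Lemma 7 they depend neither on $\gamma$ nor on the basis.

**Walls.** The *walls* of $J$ are the following families of oriented hyperplanes, indexed by a set $I$.

* In type $A$, $I=\{0,\dots,n\}$ and the $i$-th family is $s_i\in\lambda_n+\mathbb Z$. The orientations are $\ell_0=s_0$, and $\ell_i=-s_i$ for $i\ge1$.
* In type $C$, $I=\{1,\dots,n\}$ and the $i$-th family is $s_i\in\frac12+\mathbb Z$. The orientation is $\ell_i=s_i$.

Let $w(H)$ be the number of families containing $H$. It is $0$ or $1$, except that it can be $2$ for $\mathfrak{sl}_2$. We call $V$ **$J$-admissible** if its exponents along every rational hyperplane $H$ lie in the interval $[0,w(H)]$.

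### 1.3. New results

For $J\in\mathcal J$ we construct in §4 a homomorphism $U\to\operatorname{Mat}_{d(J)}(D)$ with kernel $J$. It makes $V^{d(J)}$ a $\mathfrak g$-module. If $V$ is irreducible, this module has a unique simple submodule, which we denote by $L(J,V)$.

**Theorem A (classification).**

1. The map $(J,V)\mapsto L(J,V)$ is a bijection from pairs consisting of $J\in\mathcal J$ and an isomorphism class of irreducible difference systems onto the isomorphism classes of simple $\mathfrak g$-modules of finite nonzero rank. The module $L(J,V)$ has annihilator $J$ and rank $d(J)\dim_KV$.
2. The simple $R$-finite modules are exactly the finite-dimensional simple modules and the modules $L(J,V)$ for which $V$ is $J$-admissible.
3. A nonzero $R$-finite module $M$ is $R$-free if and only if $\operatorname{Ext}^i_U(F,M)=0$ for all $i<n$ and all finite-dimensional modules $F$.

For $M=L(J,V)$, the condition in (3) is automatic unless $\mathfrak g=\mathfrak{sl}_{n+1}$, $n\ge2$, and the central character is regular integral. This recovers Mendonça's freeness theorem.

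**Theorem B (intrinsic characterization).** Let $M$ be an infinite-dimensional simple $\mathfrak g$-module, and let $G$ be the adjoint group. The following are equivalent.

* (a) $M$ is finitely generated over $U(\mathfrak h')$ for some Cartan subalgebra $\mathfrak h'$.
* (b) $\operatorname{GKdim}M=n$.
* (c) For all $g$ in a dense open subset of $G$, the module $M$ is finitely generated over $U(g\mathfrak h)$, and its rank equals its Bernstein multiplicity.

Moreover, every simple cuspidal weight module is free of finite rank over $U(g\mathfrak h)$ for generic $g$.

Like Block's theorem, Theorem A uses irreducible difference systems as parameters and does not put them in a normal form. Theorem B shows why such a large parameter set is needed. Up to inner automorphisms, the simple $R$-finite modules include every simple module of Gelfand–Kirillov dimension $n$, and in particular every simple $\mathfrak{sl}_2$-module.

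**Theorem C (ranks).** For $J\in\mathcal J$, the finite ranks of simple $R$-free modules with annihilator $J$ are exactly the positive multiples of $d(J)$. In particular, $\mathfrak{sl}_{n+1}$ and $\mathfrak{sp}_{2n}$ have simple $R$-free modules of every positive finite rank.

**Theorem D (Mendonça's conjecture).** Let $n\ge2$. The infinite-dimensional simple modules in $\mathfrak A^{\rm irr}$ are the pairwise non-isomorphic modules $L(J,V_{S,z})$ with $J\in\mathcal J$, $S\subset I$ and $z\in T$. Here $V_{S,z}$ is the one-dimensional system defined by (9.1). In type $A$, each of these modules is a subquotient of an exponential tensor module or of its twist by the negative transpose $\tau$.

The twist by $\tau$ is already needed in rank one [N1].

## 2. Results used

We use Duflo's theorem that every primitive ideal is the annihilator of a simple highest weight module [Du], together with the following facts.

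**(F1)** [Ma, §§1, 3, 4, 8, 9]. A bounded module supported in one $Q$-coset has finite length. Let $L$ be an infinite-dimensional simple bounded module of degree $d$. Then $\mathfrak g$ has type $A$ or $C$, and the weights of $L$ of multiplicity $d$ are Zariski dense in $\mathfrak h^*$.

Moreover, $L$ is contained in a semisimple coherent family $\mathcal M$ of degree $d$. This means that $\dim\mathcal M_\mu=d$ for all $\mu$, and that $\operatorname{Tr}(u|_{\mathcal M_\mu})$ is polynomial in $\mu$ for each $u\in U_0$. The family $\mathcal M$ also contains a module $L(\lambda)$ of degree $d$ with $\lambda$ as in (A) or (C). Conversely, every such $L(\lambda)$ is bounded and infinite-dimensional.

These facts give $\operatorname{Ann}L=\operatorname{Ann}L(\lambda)$, as used in §1.2. Indeed, by density and semisimplicity, an element $u\in U_0$ kills $L$ if and only if $\operatorname{Tr}(uv|_{\mathcal M_\mu})=0$ for all $v\in U_0$ and all $\mu$. An element $u$ of weight $\beta$ kills the simple module $L$ if and only if $U_{-\beta}u$ does. Both statements hold equally for $L(\lambda)$.

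**(F2)** For finitely generated $M$ we have $\operatorname{GKdim}(U/\operatorname{Ann}M)\le2\operatorname{GKdim}M$ (Gabber; see [KL, Ch. 9]). The minimal nonzero nilpotent orbit $\mathcal O$ has dimension $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number [Wa]. This is at least $2n$, with equality exactly in types $A$ and $C$. Every nonzero closed $G$-stable cone in $\mathfrak g$ contains $\mathcal O$. Hence a finitely generated module of Gelfand–Kirillov dimension less than $n$ is finite-dimensional.

**(F3)** [LS1, §1.2]. Every nonzero difference system contains a nonzero holonomic $D$-submodule. Such a submodule has Gelfand–Kirillov dimension $n$ over $D$.

**Lemma 1.** An $R$-finite module $M$ has $\operatorname{GKdim}M\le n$. If its rank is zero, it is finite-dimensional.

*Proof.* Choose $R$-generators $m_j$ and $c\ge1$ such that $\mathfrak g m_j\subset\sum_l R_{\le c}\,m_l$ for all $j$. A root vector satisfies $x_\alpha r=\sigma_\alpha(r)x_\alpha$. Therefore the spaces $M_k=\sum_jR_{\le ck}\,m_j$ satisfy $\mathfrak gM_k\subset M_{k+1}$. It follows that $\operatorname{GKdim}M\le\dim\operatorname{Supp}_RM$. Now apply (F2). ∎

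## 3. Comparison with modules of degree one

In this section $\mathfrak g$ has type $A$ or $C$. For $1\le i\le n$, let $f_i$ be the matrix unit $e_{i0}$ in type $A$, and a root vector for $-\varepsilon_1-\varepsilon_i$ in type $C$. These negative root vectors commute, and their roots $\beta_i$ form a basis of $Q$.

Since the $f_i$ are ad-nilpotent, they generate an Ore set. Let $U_f$ be the localization. We embed $D$ in $U_f$ by $t^{\beta_i}\mapsto f_i$.

Suppose we are given affine functions $u_i$, $i\in I$, with linear parts $\ell_i$. For $\beta\in Q$ put
$$b_\beta=\prod_{i\in I}\ \prod_{0\le j<\ell_i(\beta)}(u_i-j)\in R .$$

**Lemma 2.** Let $J=\operatorname{Ann}L(\lambda)$ with $\lambda$ as in (A) or (C). There exist a highest weight module $X$ of degree one, a finite-dimensional module $F$ with weights in $Q$, and affine functions $u_i$ as above, with the following properties.

1. The $f_i$ act injectively on $X$ and on $L(\lambda)$.
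2. $L(\lambda)$ is a quotient of $F\otimes X$, and $X$ embeds in $F^*\otimes L(\lambda)$.
3. The $i$-th family of walls of $J$ is $u_i\in\mathbb Z$. Each root vector $x_\alpha$ acts on the localization $X_f$ as a nonzero multiple of $b_\alpha t^\alpha$.

*Proof in type A.* Let $\mathfrak p$ be the standard parabolic subalgebra whose opposite nilradical is spanned by the $f_i$. Let $Z_\lambda$ be the finite-dimensional simple $\mathfrak p$-module of highest weight $\lambda$. Then $L(\lambda)$ is a quotient of $U\otimes_{U(\mathfrak p)}Z_\lambda=\mathbb C[f_1,\dots,f_n]\otimes Z_\lambda$.

If one $f_i$ were not injective on $L(\lambda)$, it would act locally nilpotently. The $f_i$ are conjugate under the Levi subgroup, so all of them would act locally nilpotently. Then $L(\lambda)$ would be finite-dimensional, which is false.

Let $\omega$ be the first fundamental weight. Choose $a\in-\lambda_n+\mathbb Z$ with large real part, and put $c=(n+1)a$. The lowest weight of $Z_\lambda$ is $\lambda'=(\lambda_0,\lambda_n,\dots,\lambda_1)$. By the choice of $a$, the weight $\lambda'-c\omega$ lies in $Q$ and is antidominant. Let $F$ be the finite-dimensional simple module with this lowest weight, and put
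$$X=U\otimes_{U(\mathfrak p)}\mathbb C_{c\omega}=\mathbb C[f_1,\dots,f_n]\,v .$$

The $\mathfrak p$-module $F\otimes\mathbb C_{c\omega}$ maps onto $Z_\lambda$, so $F\otimes X$ maps onto $L(\lambda)$. By adjunction there is a nonzero map $X\to F^*\otimes L(\lambda)$. The $f_i$ act injectively on the target, because they act nilpotently on $F^*$. Each weight space of $X$ is spanned by one vector $f^mv$. Hence the map is injective.

Put $u_0=s_0+a$, and $u_i=-s_i-a-1$ for $i\ge1$. On $f^mv$ these act by $c-|m|$ and $-m_i-1$ respectively. For distinct $i,j\ge1$ we have
$$e_{ij}f_j\,f^mv=(m_j+1)f_if^mv,\qquad e_{0i}f_i\,f^mv=(m_i+1)(c-|m|)f^mv .$$
Thus on $X_f$,
$$e_{i0}=f_i,\qquad e_{ij}=-u_j\,f_if_j^{-1},\qquad e_{0i}=-u_0u_i\,f_i^{-1}.\tag{3.1}$$
This proves (3).

*Proof in type C.* Consider the oscillator representation on $\mathbb C[x_1,\dots,x_n]$. The root vectors for $-\varepsilon_i-\varepsilon_j$, $\varepsilon_i-\varepsilon_j$ and $\varepsilon_i+\varepsilon_j$ act by $x_ix_j$, $x_j\partial_i$ and $\partial_i\partial_j$. The coordinate $s_i$ acts by $-x_i\partial_i-\frac12$.

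The even and odd parts are simple of degree one. Their highest weights are $(-\frac12,\dots,-\frac12)$ and $(-\frac12,\dots,-\frac12,-\frac32)$. Let $X=L(\lambda^0)$ be the part for which $\lambda-\lambda^0\in Q$.

The weights $\lambda+\rho$ and $\lambda^0+\rho$ are both strictly dominant for their common integral root system, which consists of the short roots. Let $F$ be the finite-dimensional simple module with extremal weight $\lambda-\lambda^0$. By Jantzen's translation principle [Hu, Ch. 7], $L(\lambda)$ is a direct summand of $F\otimes X$, and $X$ is a direct summand of $F^*\otimes L(\lambda)$. This proves (2). It also proves (1), since $f_i=x_1x_i$ is injective on $X$.

Finally, put $u_i=s_i-\frac12$. On Laurent polynomials we have $t^\beta=x^{-\beta}$ and $\partial_i=-u_ix_i^{-1}$. This gives (3). ∎

## 4. Simple modules of finite rank

Until the proof of Theorem A(1), we continue to assume that $\mathfrak g$ has type $A$ or $C$. Let $W$ be the centralizer of $D$ in $U_f$. Decompositions of the following kind appear in [LL1, LL2], where $W$ is identified with a finite $W$-algebra. We do not need that identification.

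**Lemma 3.** $U_f=D\otimes W$.

*Proof.* Let $C$ be the weight zero part of $U_f$. Then $U_f=\bigoplus_\beta Ct^\beta$, and $R$ is central in $C$. The operators
$$\Delta_i(u)=f_iuf_i^{-1}-u=[f_i,u]f_i^{-1}$$
on $C$ commute and are locally nilpotent. Their common kernel is $W$.

Choose $h_j\in\mathfrak h$ with $\beta_i(h_j)=-\delta_{ij}$, so that $f_ih_jf_i^{-1}=h_j+\delta_{ij}$. For $y\in\ker\Delta_1$ and $k\geq1$ we have $\Delta_1\big(\binom{h_1}{k}y\big)=\binom{h_1}{k-1}y$. Induction on the order of nilpotence gives $C=\bigoplus_{k\ge0}\binom{h_1}{k}\ker\Delta_1$. Repeating the argument inside $\ker\Delta_1$ with $\Delta_2$, and so on, gives $C=R\otimes W$. ∎

For a finite-dimensional simple $W$-module $E$, let $J_E$ be the kernel of $U\to D\otimes\operatorname{End}E$. The target is a simple ring. Hence $J_E=\operatorname{Ann}_U(N\otimes E)$ for every nonzero $D$-module $N$. Multiplying elements of $\operatorname{Ann}_WE$ by monomials in the $f_i$ so that they lie in $U$, we see that
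$$J_E\subset J_{E'}\ \Longrightarrow\ E\cong E'.\tag{4.1}$$

Let $L=L(\lambda)$ and $J=\operatorname{Ann}L$ be as in Lemma 2. Then $L_f$ is a simple $U_f$-module containing $L$. Each weight space of $L_f$ is an increasing union of copies of weight spaces of $L$, and the $t^\beta$ identify these weight spaces with one another. So they all have dimension $d(J)$.

Put $E=(L_f)_\lambda$. Then $L_f=\bigoplus_\beta t^\beta E$ has the form $N\otimes E$, and $E$ is a simple $W$-module. Since the $f_i$ are ad-nilpotent, $\operatorname{Ann}_UL_f=\operatorname{Ann}_UL$. Therefore
$$J=J_E,\qquad \dim E=d(J).$$
By (4.1), $E$ is determined by $J$. This is the homomorphism $U\to\operatorname{Mat}_{d(J)}(D)$ of §1.3.

In the same way, $\operatorname{Ann}X=J_{E_0}$ with $\dim E_0=1$. By Lemma 2(3), the corresponding map $U\to D$ sends each $x_\alpha$ to a nonzero multiple of $b_\alpha t^\alpha$.

Let $\mathcal C$ be the category of $\mathfrak g$-modules on which $R\setminus\{0\}$ acts invertibly and which are finite-dimensional over $K$. If $M$ has finite rank, then $K\otimes_RM$ lies in $\mathcal C$, with $x_\alpha(r\otimes m)=\sigma_\alpha(r)\otimes x_\alpha m$. If $M$ is torsion free, then $M$ and $K\otimes_RM$ have the same annihilator, because ideals of $U$ are spanned by weight vectors.

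**Lemma 4.** Root vectors act bijectively on objects of $\mathcal C$. Thus $\mathcal C$ is the category of $B\otimes W$-modules of finite dimension over $K$. Its simple objects are the modules $V\otimes E$, where $V$ is an irreducible difference system and $E$ is a finite-dimensional simple $W$-module. Both factors are unique up to isomorphism.

*Proof.* Let $Y\in\mathcal C$. The vectors killed by a power of $x_\alpha$ form a subobject $Y'$, and $x_\alpha^kY'=0$ for some $k$.

Consider the ideal generated by $x_\alpha^k$ in the enveloping algebra of the corresponding $\mathfrak{sl}_2$. It is stable under the adjoint group, so it contains the $k$-th powers of three nilpotent elements forming a basis of $\mathfrak{sl}_2$. By the PBW theorem it has finite codimension. Hence a nonzero element of $R$ kills $Y'$, and $Y'=0$. An injective $\sigma_\alpha$-semilinear endomorphism of $Y$ is bijective, which proves the first two claims.

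Since $K^Q=\mathbb C$, homomorphisms of difference systems that are linearly independent over $\mathbb C$ are linearly independent over $K$. So Hom spaces between difference systems are finite-dimensional, and $\operatorname{End}_BV=\mathbb C$ for irreducible $V$. In particular, each $V\otimes E$ is simple.

Conversely, let $Y$ be simple and let $V\subset Y$ be a simple $B$-submodule. Then $Y=\sum_{y\in W}yV$ is $V$-isotypic. Hence $Y\cong V\otimes\operatorname{Hom}_B(V,Y)$, and the second factor is a simple $W$-module. ∎

The centre of $U$ lies in $W$, so it acts on $V\otimes E$ by a character. Let $\mathfrak a$ be the annihilator of the finite-dimensional simple $\mathfrak g$-module with this central character. If there is no such module, put $\mathfrak a=U$. By Weyl's theorem, $\mathfrak a$ kills every finite-dimensional subquotient of $V\otimes E$. Also $\mathfrak a\cap R\ne0$.

The next lemma extends Block's socle construction.

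**Lemma 5.** Each simple object $V\otimes E$ of $\mathcal C$ has a unique simple $\mathfrak g$-submodule $L$. It is contained in every nonzero submodule, and $K\otimes_RL=V\otimes E$.

*Proof.* Every nonzero $\mathfrak g$-submodule spans $V\otimes E$ over $K$. Hence any two of them have nonzero intersection. It remains to show that a simple submodule exists.

Choose a nonzero holonomic $N\subset V$ by (F3). Every nonzero finitely generated $\mathfrak g$-submodule of $N\otimes E$ has Gelfand–Kirillov dimension at most $n$. It has dimension exactly $n$, because it is torsion free over $R$. Choose such a submodule $M$ with the smallest Bernstein multiplicity.

Let $0\ne M'\subset M$. By additivity of multiplicity, $\operatorname{GKdim}M/M'<n$. By (F2), $M/M'$ is finite-dimensional, so $\mathfrak aM\subset M'$. Since $\mathfrak a\cap R\neq0$, we have $\mathfrak aM\ne0$. Therefore $\mathfrak aM$ is simple. ∎

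In particular, every $J_E$ is a primitive ideal. For $J=J_E\in\mathcal J$, we define $L(J,V)$ to be the module $L$ of Lemma 5.

**Proof of Theorem A(1).** Lemmas 4 and 5 show that the modules $L(J,V)$ are pairwise non-isomorphic and have the stated ranks and annihilators.

Now let $\mathfrak g$ be of any type. Let $M$ be simple of rank $r$ with $0<r<\infty$, and put $J=\operatorname{Ann}M$. The $R$-torsion of $M$ is a proper $\mathfrak g$-submodule, so it is zero. The algebra $U_0$ acts $K$-linearly on $K\otimes_RM$. Hence $U_0/(J\cap U_0)$ embeds in $\operatorname{Mat}_r(K)$ and satisfies the standard identity of degree $2r$.

By Duflo's theorem, $J=\operatorname{Ann}L(\mu)$ for some $\mu$. The nonzero weight spaces of $L(\mu)$ are finite-dimensional simple $U_0$-modules. By the theorems of Burnside and Amitsur–Levitzki, they have dimension at most $r$. The module $L(\mu)$ is infinite-dimensional because $J\cap R=0$. Thus $J\in\mathcal J$, and $\mathfrak g$ has type $A$ or $C$.

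Every nonzero subobject of $K\otimes_RM$ meets $M$, so $K\otimes_RM$ is simple in $\mathcal C$. It is therefore of the form $V\otimes E$ with $J_E=J$, and $M\cong L(J,V)$. ∎

The following lemma lets us change $J$ while keeping $V$ fixed.

**Lemma 6.** Let $Y\in\mathcal C$ have all its $B$-composition factors isomorphic to $V$.

1. If $\operatorname{Ann}Y\subset J_E$, then $V\otimes E$ is a subquotient of $Y$ in $\mathcal C$.
2. If $F$ is finite-dimensional with weights in $Q$, then $F\otimes Y$ lies in $\mathcal C$, and all its $B$-composition factors are isomorphic to $V$.

*Proof.* (1) The composition factors of $Y$ in $\mathcal C$ have the form $V\otimes E_j$. A product of the ideals $J_{E_j}$ kills $Y$, so it lies in the prime ideal $J_E$. Hence $J_{E_j}\subset J_E$ for some $j$, and $E_j\cong E$ by (4.1).

(2) For $\nu\in Q$, let $Y\langle\nu\rangle$ be the $B$-module obtained from $Y$ by letting each $h\in\mathfrak h$ act as $h+\nu(h)$. There is an isomorphism
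$$Y\langle\nu\rangle\to Y,\qquad y\mapsto t^\nu y.\tag{4.2}$$
As an $R$-module, $F\otimes Y$ is a finite direct sum of modules $Y\langle\nu\rangle$. So it lies in $\mathcal C$. Choose a complete $\mathfrak h$-stable flag in $F$ with $f_iF_k\subset F_{k-1}$ for all $i$ and $k$. The spaces $F_k\otimes Y$ form a filtration by $B$-submodules whose quotients have the form $Y\langle\nu\rangle$. ∎

## 5. Exponents and stable lattices

A *lattice* in a finite-dimensional $K$-vector space is a finitely generated $R$-submodule that spans it. For an irreducible hypersurface $H\subset\mathfrak h^*$, write $\Lambda_H=R_H\Lambda$. Any two lattices have the same localization at all but finitely many $H$.

For a lattice $\Lambda$ in a difference system $V$ and for $\beta\in Q$, put
$$\Lambda_H(\beta)=(t^{-\beta}\Lambda)_H=t^{-\beta}\Lambda_{H+\beta}.$$
Let $Q_H$ be the stabilizer of $H$ in $Q$.

The next lemma is in the spirit of the Ore–Sato theorem and of [Sa]. For related invariants in one variable, see [vH, HC].

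**Lemma 7.** For each $H$ there are $R_H$-lattices $V_H^+$ and $V_H^-$ in $V$ such that the following hold for every lattice $\Lambda$.

1. If $H$ is a rational hyperplane oriented by $\ell$, then $\Lambda_H(\beta)=V_H^\pm$ for $\pm\ell(\beta)\gg0$.
2. For any other $H$, we have $V_H^+=V_H^-=\Lambda_H(\beta)$ for all $\beta$ outside finitely many cosets of $Q_H$.
3. We have $t^\beta V_H^\pm=V_{H+\beta}^\pm$, where translates carry the same orientation.
4. We have $V_H^+=V_H^-=\Lambda_H$ for all $H$ outside finitely many $Q$-orbits.

*Proof.* Suppose that $H+p\beta=H$ for an integer $p\ne0$. For $x\in H$, the line $x+\mathbb C\beta$ meets $H$ infinitely often, so it lies in $H$. It follows that $Q/Q_H\cong\mathbb Z^k$ with $k\ge1$, and that $k=1$ exactly when $H$ is a rational hyperplane.

Extend a basis of $Q_H$ to a basis of $Q$. Let $\Gamma$ consist of these basis vectors and their negatives. For all but finitely many hypersurfaces $H'$ we have
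$$(t^{-\gamma}\Lambda)_{H'}=\Lambda_{H'}\quad\text{for all }\gamma\in\Gamma.\tag{5.1}$$
Take $H'=H+\beta$ and apply $t^{-\beta}$. We obtain $\Lambda_H(\beta+\gamma)=\Lambda_H(\beta)$ for all $\gamma\in\Gamma$, provided that $\beta$ avoids finitely many cosets of $Q_H$.

Thus, outside a large box in $\mathbb Z^k$, the lattice $\Lambda_H(\beta)$ depends only on the image of $\beta$ in $\mathbb Z^k$, and it is the same at adjacent points. The complement of a box has two connected components if $k=1$ and one if $k\ge2$. Replacing $\Lambda$ by another lattice changes $\Lambda_H(\beta)$ on only finitely many cosets. This proves (1) and (2).

Part (3) follows from $t^\beta\Lambda_H(\beta+\gamma)=\Lambda_{H+\beta}(\gamma)$. For (4), fix one finite symmetric generating set $\Gamma$ of $Q$. If (5.1) holds on the whole orbit of $H$, then $\Lambda_H(\beta)$ is independent of $\beta$. This excludes only finitely many orbits. ∎

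Take $\Lambda=R^m$ and $\ell(\gamma)\gg0$. Then $V_H^+=A_{-\gamma}R_H^m$ and $V_H^-=A_\gamma R_H^m$. The exponents therefore describe the relative position of $V_H^+$ and $V_H^-$. So they are well defined and constant on $Q$-orbits. Admissibility says precisely that
$$\pi_H^{w(H)}V_H^-\subset V_H^+\subset V_H^-\quad\text{for every }H.\tag{5.2}$$

**Proposition 8.** Let $u_i$ and $b_\beta$ be as in Lemma 2. A difference system $V$ has a lattice stable under all $b_\beta t^\beta$, $\beta\in Q$, if and only if (5.2) holds.

*Proof.* Suppose that $\Lambda$ is such a lattice. Let $H$ be a rational hyperplane oriented by $\ell$, and take $\gamma$ with $\ell(\gamma)\gg0$. Apply $t^{\mp\gamma}$ to the inclusions $b_{\pm2\gamma}t^{\pm2\gamma}\Lambda\subset\Lambda$, and localize at $H$. This gives
$$\sigma_{-\gamma}(b_{2\gamma})\,V_H^-\subset V_H^+,\qquad \sigma_\gamma(b_{-2\gamma})\,V_H^+\subset V_H^- .$$
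Here
$$\sigma_{-\gamma}(b_{2\gamma})=\prod_{i\in I}\ \prod_{-\ell_i(\gamma)\le j<\ell_i(\gamma)}(u_i-j).$$
A factor $u_i-j$ vanishes on $H$ only if $H$ belongs to the $i$-th family, and then $\ell_i=\ell$. Hence this product has order $w(H)$ along $H$. For the same reason, $\sigma_\gamma(b_{-2\gamma})$ has order zero. This proves (5.2). For the other hypersurfaces, (5.2) holds by Lemma 7(2).

Conversely, assume (5.2). Let $j(H)$ be the number of indices $i$ for which $u_i$ is constant on $H$ with value in $\mathbb Z_{\ge0}$. Define
$$\Omega^H=V_H^++\pi_H^{j(H)}V_H^-,\qquad \Omega=\bigcap_H\Omega^H .$$

If $H$ is not a wall, then $\Omega^H=V_H^+=V_H^-$. In an orbit of walls, far in the negative direction we have $j(H)=0$ and $\Omega^H=V_H^-$. Far in the positive direction we have $j(H)=w(H)$ and $\Omega^H=V_H^+$.

Fix a free lattice $\Lambda$. By these observations and Lemma 7, $\Omega^H=\Lambda_H$ for all but finitely many $H$. Since $\Lambda=\bigcap_H\Lambda_H$, there is a nonzero $r\in R$ with $r\Lambda\subset\Omega\subset r^{-1}\Lambda$. So $\Omega$ is a lattice.

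The order of $b_\beta$ along $H+\beta$ is the number of indices $i$ for which $u_i$ is a negative integer on $H$ and a nonnegative integer on $H+\beta$. This number is at least $j(H+\beta)-j(H)$. By Lemma 7(3), it follows that $b_\beta t^\beta\Omega^H\subset\Omega^{H+\beta}$ for every $H$. Hence $b_\beta t^\beta\Omega\subset\Omega$. ∎

The same proof works with no walls and with $b_\beta=1$. So if all exponents of $V$ vanish, then $\bigcap_HV_H^+$ is a lattice stable under all $t^\beta$.

## 6. Proof of Theorem A(2)

By Lemma 1 and Theorem A(1), we only need to decide when $L(J,V)$ is $R$-finite. Write $J=J_E$. By Lemma 5, $L(J,V)$ is $R$-finite if and only if $V\otimes E$ has a $\mathfrak g$-stable lattice.

Having a $\mathfrak g$-stable lattice passes to subobjects in $\mathcal C$ by taking intersections, and to quotients by taking images. It also passes from $Y$ to $F\otimes Y$ when $F$ is finite-dimensional.

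Take $X$ and $F$ from Lemma 2, and write $\operatorname{Ann}X=J_{E_0}$. For any module $M$, the annihilator of $F\otimes M$ is the kernel of $U\to\operatorname{End}F\otimes(U/\operatorname{Ann}M)$. So it depends only on $\operatorname{Ann}M$. Lemma 2(2) therefore gives
$$\operatorname{Ann}\big(F\otimes(V\otimes E_0)\big)=\operatorname{Ann}(F\otimes X)\subset J_E,$$
$$\operatorname{Ann}\big(F^*\otimes(V\otimes E)\big)=\operatorname{Ann}(F^*\otimes L(\lambda))\subset J_{E_0}.$$
By Lemma 6,
$$V\otimes E\ \text{ is a subquotient of }\ F\otimes(V\otimes E_0),\tag{6.1}$$
and $V\otimes E_0$ is a subquotient of $F^*\otimes(V\otimes E)$. Hence $V\otimes E$ has a $\mathfrak g$-stable lattice if and only if $V\otimes E_0=V$ has one.

A lattice in $V\otimes E_0$ is $\mathfrak g$-stable exactly when it is stable under $b_\alpha t^\alpha$ for all roots $\alpha$. Every $\beta\in Q$ is a sum of roots $\alpha_1+\dots+\alpha_k$ with no cancellation in any coordinate. To see this, write $\beta$ as a sum of vectors $\pm\varepsilon_i$ without cancellation and group them in pairs, using opposite signs in type $A$. For such a sum,
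$$b_{\alpha_1}t^{\alpha_1}\cdots b_{\alpha_k}t^{\alpha_k}=b_\beta t^\beta .$$
So $\mathfrak g$-stability is the condition of Proposition 8, and the theorem follows. ∎

This also identifies the simple module. If $\Lambda\subset V\otimes E$ is any $\mathfrak g$-stable lattice, then $\Lambda/L(J,V)$ is finite-dimensional by Lemma 1. Hence
$$L(J,V)=\mathfrak a\Lambda .$$
When the central character is not regular integral, the stable lattice is therefore unique and equals $L(J,V)$.

## 7. Proof of Theorem A(3)

Let $M\ne0$ be $R$-finite. Put
$$\mathcal H^q(M)=\bigoplus_{\mu\in\mathfrak h^*}\operatorname{Ext}^q_R(\mathbb C_\mu,M).$$
Up to reindexing, these are the derived weighting functors of [Me].

The summand for $\mu$ is the cohomology of the Koszul complex $M\otimes\bigwedge^\bullet\mathfrak h^*$ of the operators $h-\mu(h)$. A root vector $x_\alpha$ gives a chain map from the complex for $\mu$ to the complex for $\mu+\alpha$. An element $h\in\mathfrak h$ acts on the cohomology for $\mu$ by $\mu(h)$. So $\mathcal H^q(M)$ is a weight $\mathfrak g$-module. For finite-dimensional $F$, decomposing $F^*$ into weight spaces gives $\mathcal H^q(F^*\otimes M)\cong F^*\otimes\mathcal H^q(M)$.

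Let $\delta\le n$ be the least $q$ with $\mathcal H^q(M)\ne0$. It is the minimum of the depths of $M$ at the maximal ideals of $R$. By the Auslander–Buchsbaum formula and the Quillen–Suslin theorem, $M$ is free if and only if $\delta=n$.

The Hochschild–Serre spectral sequence of the subalgebra $\mathfrak h\subset\mathfrak g$ [HS] is
$$E_1^{p,q}=H^q\Big(\mathfrak h,\operatorname{Hom}\big(\textstyle\bigwedge^p(\mathfrak g/\mathfrak h),F^*\otimes M\big)\Big)\ \Longrightarrow\ \operatorname{Ext}^{p+q}_U(F,M).$$
Its rows with $q<\delta$ vanish. Thus $\operatorname{Ext}^i_U(F,M)=0$ for $i<\delta$, and $\operatorname{Ext}^\delta_U(F,M)$ is the kernel of
$$d_1:\ \mathcal H^\delta(F^*\otimes M)_0\longrightarrow\bigoplus_{\alpha}\mathcal H^\delta(F^*\otimes M)_\alpha ,$$
where $\alpha$ runs over the roots.

To compute $d_1$, extend a cocycle $c$ on $\mathfrak h$ by zero on the root spaces. Then $(dc)(x_\alpha,h_1,\dots,h_\delta)=x_\alpha\, c(h_1,\dots,h_\delta)$. So $d_1$ is given by the action of the root vectors, and
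$$\operatorname{Ext}^\delta_U(F,M)\cong\operatorname{Hom}_{\mathfrak g}\big(F,\mathcal H^\delta(M)\big).\tag{7.1}$$

If $M$ is free, then $\delta=n$, and the required vanishing follows.

Suppose that $M$ is not free, so that $\delta<n$. The weights of $\mathcal H^\delta(M)$ lie in the non-free locus of $M$, which is a proper closed subset of $\mathfrak h^*$. Since $\operatorname{Ext}^\delta_R(\mathbb C_\mu,M)\cong\operatorname{Tor}^R_{n-\delta}(\mathbb C_\mu,M)$, the weight multiplicities are bounded by the ranks in a finite free resolution of $M$.

By (F1), $\mathcal H^\delta(M)$ has a simple submodule $F$. This submodule is finite-dimensional, because its weights are not Zariski dense. By (7.1), $\operatorname{Ext}^\delta_U(F,M)\ne0$. ∎

## 8. Proof of Theorem B

The implication (c)⇒(a) is clear, and (a)⇒(b) follows from Lemma 1 and (F2).

Assume (b), and identify $\mathfrak g^*$ with $\mathfrak g$. Choose a good filtration on $M$, and let $\mathcal V$ be the support of $\operatorname{gr}M$. It is a cone of dimension $n$, contained in the associated variety of $\operatorname{Ann}M$. That variety is a closed $G$-stable subset of the nilpotent cone, and it has dimension at most $2n$ by (F2). Hence $\mathfrak g$ has type $A$ or $C$, $\dim\mathcal O=2n$, and $\mathcal V\subset\mathcal O\cup\{0\}$.

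The cone $\mathcal Z=\mathcal O\cap\mathfrak h^\perp$ also has dimension $n$:

* In type $A$, it consists of the nonzero matrices $(x_i\xi_j)$ with $x_i\xi_i=0$ for all $i$. The pairs $(x,\xi)$ satisfying these equations form a variety of dimension $n+1$, and a matrix determines its pair up to rescaling.
* In type $C$, we have $\mathcal O=(\mathbb C^{2n}\setminus0)/\pm1$, and $\mathcal Z$ is defined by the $n$ equations $x_i\xi_i=0$.

We now count dimensions as in Kleiman's transversality theorem. The group $G$ acts transitively on $\mathbb P\mathcal O$, which has dimension $2n-1$. Therefore the variety
$$\{(g,v,z)\in G\times\mathbb P\mathcal V\times\mathbb P\mathcal Z:\ v=gz\}$$
has dimension $2(n-1)+\dim G-(2n-1)=\dim G-1$. For $g$ outside the closure of its image in $G$, we have $\mathcal V\cap(g\mathfrak h)^\perp=\{0\}$.

For such $g$, the quotient $\operatorname{gr}M/(g\mathfrak h)\operatorname{gr}M$ is finite-dimensional. By the graded Nakayama lemma, $\operatorname{gr}M$ is finitely generated over $S(g\mathfrak h)$. Hence $M$ is finitely generated over $U(g\mathfrak h)$, and the chosen filtration is also good over this polynomial ring. The rank and the Bernstein multiplicity both equal $\lim_k n!\,k^{-n}\dim M_k$. This proves (c).

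Finally, let $M$ be simple cuspidal. Thus $M$ is a weight module with finite multiplicities on which all root vectors act bijectively. It is bounded and infinite-dimensional, so $\operatorname{GKdim}M=n$.

A root vector $x$ acts bijectively on $N\otimes M$ for every finite-dimensional nilpotent $\mathbb Cx$-module $N$. Hence the first page of the Hochschild–Serre spectral sequence for $\mathbb Cx\subset\mathfrak g$, with coefficients in $F^*\otimes M$, vanishes. So $\operatorname{Ext}^\bullet_U(F,M)=0$ for all finite-dimensional $F$. By (c) and Theorem A(3), $M$ is free over $U(g\mathfrak h)$ for generic $g$. ∎

**Example.** Let $\mathfrak g=\mathfrak{sl}_{n+1}$ with $n\ge2$, and let $\alpha_1$ be the first simple root. The module $L(-\alpha_1)$ has Gelfand–Kirillov dimension $n$ and a nonsplit extension with trivial quotient. So it is finitely generated over a generic Cartan subalgebra, but it is not free of finite rank over any Cartan subalgebra. Thus the condition in Theorem A(3) can fail for infinite-dimensional simple modules.

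## 9. Ranks and Mendonça's conjecture

### Proof of Theorem C

By Theorem A, every such rank is a multiple of $d(J)$. Conversely, fix $m\ge1$.

The algebra $D$ is a tensor product of $n$ copies of $\mathbb C[x^{\pm1}]\langle\theta\rangle$, where $\theta=x\partial_x$. The latter algebra has a simple module that is free of rank one over $\mathbb C[\theta]$, namely $\mathbb C[\theta]$ with $x$ acting by the shift.

For $m\ge2$, consider the simple module $N_m=\mathbb C[x^{\pm1}]\exp(x^{m-1}+x^{-1})$. In its monomial basis,
$$\theta\cdot x^k=(m-1)x^{k+m-1}+kx^k-x^{k-1}.$$
This formula shows that $1,\dots,x^{m-1}$ generate $N_m$ over $\mathbb C[\theta]$ and are linearly independent modulo $\theta N_m$. The $\mathbb C[\theta]$-torsion of $N_m$ is a finite-dimensional submodule, so it is zero. Hence $N_m$ is free of rank $m$.

Taking outer tensor products, we obtain a simple $D$-module $N$ that is $R$-free of rank $m$. Then $V=K\otimes_RN$ is irreducible. For $J=J_E$, the module $N\otimes E$ is a free $\mathfrak g$-stable lattice of rank $m\,d(J)$ in $V\otimes E$.

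By Lemma 1, the quotient $(N\otimes E)/L(J,V)$ is finite-dimensional. The root vector $f_1$ acts on it both surjectively and nilpotently, so it is zero. Thus $N\otimes E$ is simple. The last assertion of the theorem follows by taking $E=E_0$. ∎

### Proof of Theorem D

**Step 1: the simple objects of $\mathfrak A^{\rm irr}$ are those with $\dim_KV=1$.** Let $L=L(J,V)$ be $R$-finite, with $J=J_E$ and $d=\dim E$. Membership in $\mathfrak A^{\rm irr}$ means that $L\otimes_R\mathbb C_\mu$ is a simple $U_0$-module of dimension $\operatorname{rank}L$ for some $\mu$.

The algebra $U_0/(J\cap U_0)$ embeds in $R\otimes\operatorname{End}E$, so it satisfies the standard identity of degree $2d$. Its finite-dimensional simple modules therefore have dimension at most $d$. So membership forces $\dim_KV=1$.

Conversely, let $\dim_KV=1$. Write an element $y\in W$ as $p^{-1}u$, where $p$ is a monomial in the $f_i$ and $u\in U$. Let $p'$ be the corresponding monomial in the opposite root vectors. Then $p'p$ and $p'u$ lie in $U_0$. By Lemma 4, $y$ acts on $V\otimes E$ as $(p'p)^{-1}(p'u)$.

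By the Cayley–Hamilton theorem, this operator lies in the $K$-span of the image of $U_0$. That span is therefore all of $\operatorname{End}_K(V\otimes E)$. Hence $U_0$ acts irreducibly on the generic fibres of $L$.

**Step 2: the admissible systems of dimension one.** For $S\subset I$ and $z\in T=\operatorname{Hom}(Q,\mathbb C^*)$, define $V_{S,z}=K\varphi$ by
$$t^\beta\varphi=z(\beta)\prod_{i\in S}\frac{\Gamma(u_i+1-\ell_i(\beta))}{\Gamma(u_i+1)}\ \varphi .\tag{9.1}$$
Each quotient of Gamma functions is a rational function. The exponent of $V_{S,z}$ is $1$ along the walls in the families $i\in S$, and $0$ elsewhere.

Since $n\ge2$, the families of walls are distinct $Q$-orbits. So an admissible one-dimensional system $V$ has the same exponents as $V_{S,1}$ for a unique $S$. Divide the coefficients $A_\beta$ of $V$ by those of $V_{S,1}$. All exponents of the resulting system vanish.

By the remark after Proposition 8, this system has a lattice stable under all $t^\beta$ which is an intersection of local lattices. Since $R$ is factorial, the lattice is free of rank one. Each $t^\beta$ multiplies a generator by a unit of $R$, that is, by a constant $z(\beta)$. Hence $V\cong V_{S,z}$.

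The character $z$ is unique. Indeed, comparing leading forms shows that a constant quotient $\sigma_\beta(r)/r$ equals $1$. Together with Theorem A, this proves the first assertion.

**Step 3: exponential tensor modules.** Let $\mathfrak g=\mathfrak{sl}_{n+1}$, and use the notation from the proof of Lemma 2. Writing $x_i=f_i$, the Lie algebra acts on $U\otimes_{U(\mathfrak p)}Z_\lambda=\mathbb C[x_1,\dots,x_n]\otimes Z_\lambda$ by differential operators. This gives a homomorphism
$$\psi:U\to\mathcal A_n\otimes\operatorname{End}Z_\lambda,\qquad \psi(f_i)=x_i,\qquad \psi(h)=\sum_i\beta_i(h)\,x_i\partial_i+h|_{Z_\lambda},$$
where $\mathcal A_n$ is the Weyl algebra. Its kernel is contained in $J=\operatorname{Ann}L(\lambda)$.

For $S\subset\{1,\dots,n\}$ and $\kappa\in(\mathbb C^*)^n$, let $P$ be the $\mathcal A_n$-module with generator $p$ and relations
$$\partial_ip=\kappa_ip\quad(i\in S),\qquad x_ip=\kappa_ip\quad(i\notin S).$$
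It is a partial Fourier transform of a module $\mathbb C[x]e^{g}$ with $g$ linear, and it is free on $p$ over $\mathbb C[x_1\partial_1,\dots,x_n\partial_n]$. The modules $P\otimes Z_\lambda$ are exponential tensor modules in the sense of [GN], up to the numbering of the indices and the twist $\tau$.

Put $Y=K\otimes_R(P\otimes Z_\lambda)$. As a $B$-module, $Y$ is a direct sum of one-dimensional systems, one for each vector in a weight basis of $Z_\lambda$. All weights of $Z_\lambda$ lie in $c\omega+Q$. By (4.2), every summand is isomorphic to the system obtained by using the weight $c\omega$.

In that system $u_i=-x_i\partial_i-1$ for $i\ge1$, and therefore
$$f_ip=-\kappa_i^{-1}(u_i+1)\,p\quad(i\in S),\qquad f_ip=\kappa_ip\quad(i\notin S).$$
By (9.1), this system is $V_{S,z}$, and every $z\in T$ arises from a suitable $\kappa$.

Since $\operatorname{Ann}Y=\ker\psi\subset J$, Lemma 6 shows that $V_{S,z}\otimes E\cong Y'/Y''$ for subobjects $Y''\subset Y'\subset Y$. The image of $Y'\cap(P\otimes Z_\lambda)$ in this quotient is nonzero. By Lemma 5 it contains $L(J,V_{S,z})$. This proves the assertion when $0\notin S$.

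**Step 4: the case $0\in S$.** Let $L=L(J,V_{S,z})$ and $Y_0=V_{S,z}\otimes E_0$. Twisting (6.1) by $\tau$ shows that $K\otimes_RL^\tau$ is a subquotient of $F^\tau\otimes Y_0^\tau$. By Lemma 6(2), $L^\tau\cong L(J',V')$ for some $J'$, where $V'$ is the one-dimensional $B$-module underlying $Y_0^\tau$.

By (3.1), $f_i$ acts on $Y_0^\tau$ by the operator $-e_{0i}=u_0u_i\,t^{-\beta_i}$ of $Y_0$. Because $0\in S$, the factor $u_0$ cancels against the coefficient in (9.1). So $f_i$ multiplies $\varphi$ by a nonzero polynomial in $s_i$ alone.

Since $n\ge2$, these polynomials and all their shifts are units along every hyperplane $s_0=\text{const}$. Hence $V'$ has exponent zero along these hyperplanes. The module $L^\tau$ is $R$-finite, so $V'$ is $J'$-admissible. By Step 2, $V'\cong V_{S',z'}$ with $0\notin S'$. Step 3 now applies to $L^\tau$, which completes the proof. ∎
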